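\documentclass[12pt]{amsart}
\usepackage{amssymb,fullpage,hyperref}
\newcommand{\Q}{\mathbb Q}\newcommand{\Z}{\mathbb Z}\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}\newcommand{\PP}{\mathbb P}\newcommand{\G}{\mathbb G}
\newcommand{\M}{\mathbb M}\newcommand{\Qbar}{{\overline{\Q}}}
\newcommand{\cG}{\mathcal G}\newcommand{\cK}{\mathcal K}\newcommand{\cL}{\mathcal L}
\newcommand{\cU}{\mathcal U}\newcommand{\cV}{\mathcal V}\newcommand{\cY}{\mathcal Y}
\newcommand{\fa}{\mathfrak a}\newcommand{\fb}{\mathfrak b}\newcommand{\fp}{\mathfrak p}
\DeclareMathOperator{\Gal}{Gal}\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\rank}{rank}\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\PGL}{PGL}\DeclareMathOperator{\GL}{GL}
\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
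\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}

\begin{document}
\title[Descent and elliptic Chabauty]{Descent and elliptic Chabauty for generalized Fermat equations over number fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that descent brings every hyperbolic generalized Fermat equation, and every hyperelliptic curve, within the range of Chabauty's theorem, over any number field. The ratio of rank to dimension can be made arbitrarily small, using only twisted powers of one elliptic curve. The proof uses unramified correspondences with Shimura curves, Iwasawa theory at a supersingular prime, and $p$-adic transcendence.
\end{abstract}
\maketitle

\section{Introduction}

A solution of $Ax^a+By^b=Cz^c$ in the integers of a number field is \emph{primitive} if $x,y,z$ generate the unit ideal. The equation is \emph{hyperbolic} if $1/a+1/b+1/c<1$. The equations $x^2+y^3=z^n$ with $n=7$ \cite{PSS}, $10$ \cite{Bro,Sik}, $15$ \cite{SS} and, under GRH, $11$ \cite{FNS} were all solved according to one plan. Descent lifts the primitive solutions to finitely many curves. One discards the curves that fail a local test, and seeks maps from the others to abelian varieties of small rank, so that Chabauty's method \cite{Cha,MP} applies. These are often Weil restrictions of elliptic curves, as in Bruin's elliptic Chabauty \cite{Bru}.

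In each case the ranks were computed and happened to be small. When they are not, one can descend further along an unramified cover, following Wetherell \cite{Wet}, and the basic question about the method is whether this must eventually succeed. We show that it must.

Let $X$ be a curve over a number field $K$, smooth, projective and geometrically connected. Fix a connected Galois \'etale cover of $X_\Qbar$ that is isomorphic to its conjugates over $K$. Its \emph{twists} are the covers of $X$ over $K$ that become isomorphic to it over $\Qbar$. Only finitely many twists are everywhere locally soluble, and their $K$-points cover $X(K)$. We call this finite set a \emph{covering collection}.

\begin{theorem}\label{T:main}
Suppose that $X_\Qbar$ dominates a curve of genus at least $2$ which is a Galois cover of a curve of genus at most $1$. Let $E/\Q$ be an elliptic curve without complex multiplication, and let $\varepsilon>0$. Then $X$ has a covering collection such that the Jacobian of each member has a nonzero quotient $A$ over $K$, isomorphic over $\Qbar$ to a power of $E$, with
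\[
\rank A(K)\le\varepsilon\dim A .
\]
\end{theorem}

The hypothesis holds for all hyperelliptic and superelliptic curves of genus at least $2$, and for all twists of $X(n)$ with $n\ge7$.

\begin{corollary}\label{C:fermat}
Consider a hyperbolic equation $Ax^a+By^b=Cz^c$, with $ABC\neq0$, over a number field. There are a finite extension $K$ and finitely many curves $Y/K$ with nonconstant maps $t\colon Y\to\PP^1$ such that each $\Jac Y$ has a quotient as in theorem \ref{T:main}, and for each primitive solution with $xyz\ne0$ the number $Ax^a/Cz^c$ lies in some $t(Y(K))$. For $x^2+y^3=z^n$ over $\Z$, with $n\ge7$, one may take $K=\Q$.
\end{corollary}

Indeed, the solutions lift to the points, over one number field, of a Galois cover of $\PP^1$ of genus at least $2$ \cite{DG}. In the last case the Frey curves give rational points on finitely many twists of $X(n)$, as in \cite{PSS}.

One earlier approach to these curves is Kim's nonabelian method. Ellenberg and Hast \cite{EH}, building on Coates and Kim \cite{CK}, used it to prove finiteness for solvable Galois covers of $\PP^1$ over $\Q$. They pass to a cover with a CM quotient, using the correspondences of Bogomolov and Tschinkel \cite{BT1} and Poonen \cite{Poo}. We borrow that first step. Their argument then avoids the Mordell--Weil rank, whereas we have to bound it.

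In another direction, OpenAI has just released formal proofs of Beal's conjecture and of an effective $abc$ inequality; see the accounts in \cite{Chi,BR}. We do not use them. Bounds for the points of $X$ do not bound the ranks of the Jacobians of its covers.

The difficulty over a general field is the following. The Galois cohomology group containing $A(K)\otimes\Q_p$ has dimension at least $[K:\Q]\dim A$, so we must save an unbounded factor. We map a cover of $X$ to a Shimura curve over a totally real field of large degree $N$. Hecke operators at a few primes above $p$ then produce twisted powers of $E$, split by towers that are deeply ramified only at those few primes. There a local argument shows that global points often fail to span the Lie algebra. A transcendence theorem shows that they would nearly span it unless the rank were small. The factor saved is proportional to $N$.

Our proof gives no bound on the degree of the cover. It shows that the rank condition can always be met; it does not list the solutions of $x^2+y^3=z^n$ for any new $n$.

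\section{Quotients of unramified covers}\label{S:quot}

In this section we work over $\Qbar$ and show that the \'etale covers of $X$ dominate every curve. For hyperelliptic $X$ this was conjectured by Bogomolov and Tschinkel \cite{BT1,BT2}, who treated, as did Bogomolov and Qian \cite{BQ}, targets whose Belyi indices have only small prime factors. The use of torsion points below is theirs.

An \emph{orbifold} is a curve with a positive integer $m(P)$ at each point, equal to $1$ outside finitely many \emph{cone points}. A morphism $(C,m)\to(C',m')$ is a nonconstant map $f$ with $m'(f(P))\mid e_f(P)m(P)$ for all $P$. It is \'etale if equality always holds. Write $\mathcal X\Rightarrow\mathcal X'$ if an \'etale cover of $\mathcal X$ has a morphism to $\mathcal X'$. \'Etale covers pull back, so this relation is transitive.

We write $(m_1,\dots,m_r)$ for $\PP^1$ with cone points of these orders, $\Delta(m)=(m,m,m)$, and $(J;m)$ for an elliptic curve with a cone point of order $m$ at the origin. Let $J_0$ have $j$-invariant $0$. Multiplication by $t$ gives an \'etale cover of $(J;m)$ with cone points at $J[t]$. Taking $t=2$ or $3$ and dividing by $\pm1$ or $\mu_3$, we get
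\begin{equation}\label{E:lattes}
(J;m)\Rightarrow(2m,2m,2m,2m)\Rightarrow\Delta(2m),\qquad (J_0;m)\Rightarrow\Delta(3m).
\end{equation}

\begin{lemma}\label{L:start}
If $\mathcal X$ is a hyperbolic orbifold of genus at most $1$, then $\mathcal X\Rightarrow\Delta(6)$.
\end{lemma}

\begin{proof}
First let $\mathcal X=(2,2,2,2,2)$. The double cover branched at four cone points gives $\mathcal X\Rightarrow(J;2)$. Taking $t=3$ above and dividing by $\pm1$ gives five cone points of order $2$, four of which are the roots of the $3$-division polynomial. The double cover branched at these four is $J_0$. So $\mathcal X\Rightarrow(J_0;2)\Rightarrow\Delta(6)$.

Next let $\mathcal X$ have genus $1$, so that $\mathcal X\Rightarrow(2m,2m,2m,2m)$ with $m\ge2$. The cyclic cover of degree $m$ branched at two of these points has $2m+2$ cone points of even order, and the first case applies.

Finally let $\mathcal X$ have genus $0$. We claim that it has an \'etale cover of genus $0$ and degree $>1$. If two cone orders share a factor, take a cyclic cover. Otherwise three cone orders are divisible by primes $a<b<c$. We use the following existence theorem \cite{Zan,PZ}: given two partitions of $d\ge c$ with $c+1$ parts in all, the parts having no common factor, there is a rational function branched over three points, with these partitions and $(c,1^{d-c})$ as ramification types.

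Put $j=\lfloor c/b\rfloor$, so that $(c-1)/2\le j(b-1)<c-1$. Let $i\ge1$ be least with $i(a-1)+j(b-1)\ge c-1$, and define the integer $d\ge c$ by
\[
2d=c+1+i(a-1)+j(b-1).
\]
Then $jb\le d$. We also have $ia\le d$. This is clear if $a=2$, if $i=1$, or if $(i,a)=(2,3)$. In the other cases it follows from
$i(a+1)\le3(i-1)(a-1)<3(c-1)/2<c+1+j(b-1)$.
The partitions $(a^i,1^{d-ia})$ and $(b^j,1^{d-jb})$ prove the claim.

Iterate the claim. The cone orders stay bounded and the Euler characteristic tends to $-\infty$, so eventually five cone orders share a prime factor $\ell$. The case $\ell=2$ is done. If $\ell=3$, a cyclic triple cover gives $\mathcal X\Rightarrow(J_0;3)$. If $\ell\ge5$, the hyperelliptic curve $y^\ell=x(1-x)$ is \'etale over $\Delta(\ell)$ and maps to $(2,2,2,2,2)$.
\end{proof}

\subsection{Equations}
The next lemma lets us introduce one new prime at a time.

\begin{lemma}\label{L:belyi}
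Let $q\ge5$ be prime. There is a rational function, branched only over $\{2,-2,\infty\}$ and mapping $\mu_q\cup\{0,\infty\}$ into this set, whose ramification indices have only prime factors less than $q$.
\end{lemma}

\begin{proof}
Put $w(t)=(t-1)/(t+1)$ and $\Phi(t)=w(t^q)/w(t)$. Then $\Phi$ has degree $q-1$, so its ramification indices are less than $q$. Moreover
\begin{equation}\label{E:dlog}
\frac{d\Phi}{\Phi}=2\left(\frac q{t^q-t^{-q}}-\frac1{t-t^{-1}}\right)\frac{dt}t .
\end{equation}
Let $D\subset\PP^1\times\PP^1$ be the curve $x-x^{-1}=q(y-y^{-1})$. It is smooth of bidegree $(2,2)$, so it has genus $1$. Its points outside $\G_m^2$ are the four points of $\{0,\infty\}^2$, and at each of them $x$ and $y$ have order $\pm1$.

The function $\varphi=w(x)/w(y)$ on $D$ has divisor $2(1,-1)-2(-1,1)$. It is invariant under $(x,y)\mapsto(x^{-1},y^{-1})$, so it is the quotient by this involution. The involution inverts $u=x/y^q$. Hence $u+u^{-1}=\psi(\varphi)$ for a rational function $\psi$.

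The zeros and poles of $u$ are the four boundary points, with multiplicities $q\pm1$. So $du/u$ has four zeros. On $D$ we have $(x+x^{-1})\,dx/x=q(y+y^{-1})\,dy/y$, so these zeros satisfy $x+x^{-1}=y+y^{-1}$. This forces $(x,y)=\pm(1,1)$. The symmetry $(x,y)\mapsto(-x,-y)$ shows that $u$ has index $3$ at both points, and its value there is $1$. Therefore $\psi$ is branched only over $\{2,-2,\infty\}$, with indices dividing $6$ or $q\pm1$.

Evaluating $\varphi$ and $u$ at $(\pm1,\pm1)$ and $(0,0)$ shows that $\psi$ maps $\{0,\infty,1,q,1/q\}$ into $\{2,-2,\infty\}$. The first set contains $\Phi(\mu_q\cup\{0,\infty\})$. If $t$ is a critical point of $\Phi$ with value outside that set, then $(t^q,t)\in D$ by \eqref{E:dlog}. At this point $\varphi=\Phi(t)$ and $u=1$, so $\psi(\Phi(t))=2$. Thus $\psi\circ\Phi$ is the required function.
\end{proof}

\begin{proposition}\label{P:dominate}
If $X$ is as in theorem \ref{T:main}, then $X_\Qbar\Rightarrow C$ for every curve $C$ over $\Qbar$.
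\end{proposition}

\begin{proof}
The curve $X_\Qbar$ maps to a hyperbolic orbifold of genus at most $1$, so $X_\Qbar\Rightarrow\Delta(6)$. By Belyi's theorem $\Delta(m)\Rightarrow C$ for some $m$. It remains to show that $\mathcal D=\{m:\Delta(6)\Rightarrow\Delta(m)\}$ contains all positive integers. It is closed under taking divisors.

Let $6\mid m$. The orbifold $\Delta(m)$ has cyclic \'etale covers $(m/3,m/3,m,m,m)$ and $(m/2,m/2,m,m)$. Take a double cover of the former, branched at its first four points, and a cyclic triple cover of the latter, branched at its first three. These give $\Delta(m)\Rightarrow(J;m)$ and $\Delta(m)\Rightarrow(J_0;m)$. By \eqref{E:lattes}, $\mathcal D$ contains every $2^i3^j$.

Let $e$ be the least common multiple of the indices in lemma \ref{L:belyi}. By that lemma, an \'etale cover of $\Delta(em)$ maps to $\PP^1$ with cone points of order $m$ at $\mu_q\cup\{0,\infty\}$. Dividing by $\mu_q$, and then using $X(2)\to X(1)$, we obtain
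\[
\Delta(em)\Rightarrow(m,qm,qm)\Rightarrow(2,3,qm)\Rightarrow\Delta(qm/2).
\]
So $12en\in\mathcal D$ implies $qn\in\mathcal D$. Now induct on the largest prime factor and its exponent.
\end{proof}

\section{Modular methods}\label{S:modular}

We now use Hecke operators to find twisted powers of $E$ in the Jacobians of covers of $X$.

Fix a prime $p\ge5$ of good supersingular reduction for $E$ \cite{Elk}. Let $N$ be an odd prime, and let $F/\Q$ be cyclic of degree $N$ with $p$ totally split. For instance, take $F\subset\Q(\mu_\ell)$ with $\ell$ totally split in $\Q(\mu_N,p^{1/N})$. The field $F$ is totally real. Fix distinct primes $\fp_1,\dots,\fp_k$ of $F$ above $p$, where $1\le k<N$.

Let $S=\varprojlim S_U$ be the tower of Shimura curves over $F$ for the quaternion algebra ramified at $N-1$ real places and nowhere else. The group $\G=\GL_2(\mathbb A_F^f)/\overline{F^\times}$ acts faithfully on $S$. Write $\mathrm{pr}_i\colon\G\to\PGL_2(F_{\fp_i})=\PGL_2(\Q_p)$ for the projection. We use three standard facts.

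\begin{enumerate}
\item[(S1)] Each $S_U$ is projective and connected over $F$. For small $U\subset\G$, the map $S\to S_U$ is a pro-\'etale $U$-torsor. For each real place $\tau$, the curve $S\otimes_\tau\C$ has the usual uniformization by the quaternion algebra $B_\tau$ that is ramified exactly at the other real places \cite[\S3.1]{YZZ}.
\item[(S2)] The $\Q[\G]$-module $\pi=\varinjlim\Hom_F(\Jac S_U,E_F)\otimes\Q$ is nonzero and smooth. It is a restricted tensor product over $\Q$, and its factors above $p$ are unramified principal series \cite[\S3.2]{YZZ}. Nonvanishing follows from modularity, cyclic base change, the Jacquet--Langlands correspondence and the isogeny theorem.
\item[(S3)] Let $U$ be small, let $L/F$ be finite, and let $w$ be a finite place of $L$. For a point of $S_U(L_w)$, compose the monodromy $G_{L_w}\to U$ with $\mathrm{pr}_i$. The image of inertia is infinite if $w\mid\fp_i$, finite if $w\mid p$ and $w\nmid\fp_i$, and trivial for $w$ outside a finite set depending only on $U$, $p$ and $L$.
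\end{enumerate}

The last fact comes from Carayol's models \cite[\S\S0, 1, 6]{Car}. At a prime where the level is maximal, the curves of small level have proper smooth models with \'etale transition maps. At $\fp_i$ the local system comes from a $p$-divisible group of height $2$ and dimension $1$ on these models. Its Hodge--Tate weights are distinct, so no open subgroup of inertia acts by scalars.

Let $\widetilde X$ be the universal pro-\'etale cover of $X_\Qbar$. Put $\Pi=\mathrm{Aut}(\widetilde X/X)$, with geometric subgroup $\Pi^g$, and
\[
\cV=\varinjlim_{H\subset\Pi^g}\Hom_\Qbar(\Jac(\widetilde X/H),E)\otimes\Q .
\]
Fix a continuous section $s\colon G_K\to\Pi$ such that $\widetilde X/s(G_K)$ has points over every completion of $K$. Through $s$, the group $G_K$ acts on $\cV$.

Consider morphisms $f\colon\widetilde X\to S$ that lift a nonconstant map from a finite \'etale cover of $X_\Qbar$ to some $S_U\otimes_\tau\Qbar$. They exist by proposition \ref{P:dominate}, and $\G$ acts freely on them. For such an $f$, the group $\Pi_f=\{\gamma\in\Pi:f\gamma\in\G f\}$ is open. The formula $f\gamma=r_f(\gamma)f$ defines a continuous homomorphism $r_f\colon\Pi_f\to\G$. The pullback $f^*\colon\pi\to\cV$ is $\Pi_f$-equivariant. It is injective because $G_F$ permutes the geometric components of $S_U$ transitively.

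\begin{lemma}\label{L:rigid}
The map $\mathrm{pr}_k\circ r_f$ sends open subgroups of $\Pi^g\cap\Pi_f$ to open subgroups. If $\mathrm{pr}_k\circ r_f$ and $\mathrm{pr}_k\circ r_{f'}$ are conjugate on an open subgroup of $\Pi^g$, then $f'\in\G f$.
\end{lemma}

\begin{proof}
Embed $\Qbar$ in $\C$, and let $Y$ be a sufficiently large finite \'etale cover. On the universal covering disc of $Y(\C)$, the map $f$ is $z\mapsto[h(z),g]$. Here $g\in\G$, and $h$ is a nonconstant holomorphic map to $\C\setminus\mathbb R$, equivariant for a homomorphism $\alpha\colon\pi_1(Y(\C))\to B_\tau^\times/F^\times$. Up to conjugation, $\alpha$ is the restriction of $r_f$. Its image has finite index in an arithmetic lattice. It is therefore Zariski dense, and its closure in $\PGL_2(\Q_p)$ is open.

Define $h',\alpha',\tau'$ likewise. The $F$-valued functions $\mathrm{tr}^2/\det$ of $\alpha$ and $\alpha'$ agree in $F_{\fp_k}$, hence in $F$. The first is unbounded at the real place $\tau$ only, so $\tau=\tau'$. By Zariski density, the automorphism carrying $\alpha$ to $\alpha'$ is defined over $F$. By Skolem--Noether we may assume $\alpha=\alpha'$. Equivariant harmonic maps for a Zariski dense representation are unique \cite{Cor}, so $h'$ is $h$ or $\bar h$. Both $h$ and $h'$ are holomorphic, so $h'=h$ and $f'\in\G f$.
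\end{proof}

Fix $f$, and define $L$ by $G_L=s^{-1}(\Pi_f)$. The map $f$ embeds $F$ in $L$. Put $\rho_i=\mathrm{pr}_i\circ r_f\circ s$. Choose a small $U$ and a finite extension $L'/L$ with $r_f(s(G_{L'}))\subset U$. Then $f$ carries local points of $\widetilde X/s(G_{L'})$ to local points of $S_U$ with monodromy $r_f\circ s$. So (S3) gives
\begin{equation}\label{E:ram}
\begin{gathered}
\rho_i\text{ is unramified almost everywhere, and at a place }w\mid p\\
\text{its inertia image is infinite if and only if }w\mid\fp_i .
\end{gathered}
\end{equation}

The compact group $\rho_i(G_L)$ lies in the stabilizer $\cK_i$ of a vertex or an edge of the tree of $\PGL_2(\Q_p)$. Let $Z_{i,m}$ be the set of vertices at distance $m$ from this vertex or edge. The maps $Z_{i,m}\to Z_{i,m-1}$ are $p$-to-one for $m\ge2$, and the inverse limit is $\PP^1(\Q_p)$. An open subgroup of $\cK_i$ has boundedly many orbits on the sets $Z_{i,m}$.

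An unramified principal series restricts on $\cK_i$ to the locally constant functions on $\PP^1(\Q_p)$. Hence $\pi_{\fp_i}$ contains $\Q[Z_{i,m}]$ for all $m$. Choose a nonzero finite-dimensional $G_L$-stable subspace $W$ of the product of the remaining factors of $\pi$. For $n=(n_1,\dots,n_k)$ put
\begin{equation}\label{E:Mn}
Z_n=\prod_iZ_{i,n_i},\qquad W_n=W\otimes\Q[Z_n]\subset\pi,\qquad M_n=\Ind_L^FW_n .
\end{equation}
These Galois representations have finite image.

\begin{lemma}\label{L:realize}
Fix $n_1,\dots,n_{k-1}$. The $G_K$-map $\Ind_L^KW_n\to\cV$ induced by $f^*$ has a kernel of bounded dimension as $n_k\to\infty$.
\end{lemma}

\begin{proof}
The map is $\bigoplus_jf_j^*W_n\to\cV$, where the $f_j$ are $[L:K]$ translates of $f$ under $s(G_K)$ lying in distinct $\G$-orbits. Choose an open subgroup $H\subset\Pi^g$ which, through every $r_{f_j}$, acts trivially on $W$ and on $Z_{i,n_i}$ for $i<k$, and maps into $\cK_k$.

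The Lie algebra $\mathfrak{sl}_2(\Q_p)$ is simple, with automorphism group $\PGL_2(\Q_p)$. By lemma \ref{L:rigid} and Goursat's lemma, the image of $H$ under $(\mathrm{pr}_k\circ r_{f_j})_j$ is open. So it contains $G_0^{[L:K]}$ for some open $G_0\subset\cK_k$. Each component of an element of the kernel is then fixed by $G_0$, and $G_0$ has boundedly many orbits on $Z_{k,n_k}$.
\end{proof}

\section{Local methods at $p$}\label{S:local}

In this section we show that a family of local classes in the tower is non-crystalline in a fixed positive proportion. Only \eqref{E:ram} and \eqref{E:Mn} are used from the last section. The first two lemmas adapt familiar facts about supersingular norms \cite{Haz,CG,Kob} to towers that are not Galois. We normalize valuations by $v(p)=1$.

Call an extension $\kappa'/\kappa$ of $p$-adic fields \emph{steep} if it is totally ramified of degree $p$ and $v(\mathrm{Tr}\,x)\ge v(x)+3/4$ for all $x\in\kappa'$. This is preserved by unramified base change.

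\begin{lemma}\label{L:steep}
Let $\kappa/\Q_p$ be finite, and let $\rho\colon G_\kappa\to\cK_i$ have infinite inertia image $I$. For $z\in\PP^1(\Q_p)$, let $\kappa_m$ be the field of definition of its image $z_m\in Z_{i,m}$. For all but at most two $z$, the extension $\kappa_m/\kappa_{m-1}$ is steep for all large $m$.
\end{lemma}

\begin{proof}
Exclude the common zeros of the vector fields in $\mathrm{Lie}\,I\ne0$. For large $j$, the orbit of $z$ under $I(j)=\exp(p^j\,\mathrm{Lie}\,I)$ is a disc whose radius is a constant times $p^{-j}$. So $|I(j)z_m|=\max(1,p^{m-j-a})$ for a constant $a$. In particular $\kappa_m/\kappa_{m-1}$ is totally ramified of degree $p$ for large $m$.

Let $e=e(\kappa/\Q_p)$. By Sen's theorem \cite{Sen}, the upper ramification group $I^t$ contains $I(j)$ for $t\le je-O(1)$. The formula for the different \cite[Lemma 2.1]{CG} gives
\[
v(\mathfrak D_{\kappa_m/\kappa})=\frac1e\int_{-1}^\infty\bigl(1-|I^tz_m|^{-1}\bigr)\,dt\ge m-O(1).
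\]
On the other hand, $v(\mathfrak D_{\kappa_m/\kappa_{m-1}})\le1+O(p^{-m})$ by the general bound for extensions of degree $p$. These errors are summable, so $v(\mathfrak D_{\kappa_m/\kappa_{m-1}})\to1$. Finally $v(\mathrm{Tr}\,x)\ge v(x)+v(\mathfrak D_{\kappa_m/\kappa_{m-1}})-O(p^{-m})$.
\end{proof}

\begin{lemma}\label{L:norm}
If $\kappa_0\subset\kappa_1\subset\kappa_2\subset\kappa_3$ is a tower of steep extensions, then the norm maps $E(\kappa_3)$ into $pE(\kappa_0)$.
\end{lemma}

\begin{proof}
The reduction has no point of order $p$, so we may work in the formal group. It has height $2$, so $[p](t)\equiv g(t^{p^2})\pmod p$ for some $g\in\Z_p[[t]]$. The formal sum of $p$ variables is a power series $\Psi(s_1,\dots,s_p)$ in their elementary symmetric functions. Setting the variables equal gives $\Psi(0,\dots,0,s_p)\equiv g(s_p^p)\pmod p$.

Work modulo elements of valuation at least $3/4$. For a point with parameter $t$ in a steep extension, Newton's identities give $s_1\equiv\dots\equiv s_{p-1}\equiv0$. So its norm is congruent to $g(\mathrm{Nm}(t)^p)$, which is congruent to a $p$th power $b^p$. After a second step the norm is congruent to $g(\mathrm{Nm}(b)^{p^2})\equiv[p](\mathrm{Nm}(b))$.

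The norm to $\kappa_1$ is thus $pQ+Q'$, where the parameter of $Q'$ has valuation at least $3/4$. The logarithm of the norm of $Q'$ to $\kappa_0$ has valuation at least $3/2$. Since $1/2>1/(p-1)$, this norm is divisible by $p$.
\end{proof}

Put $T=T_pE$ and $V=T[1/p]$. Let $\cG$ be the image of $G_F$ acting on all the $M_n$. It is a compact $p$-adic Lie group, so $R=\Z_p[[\cG]]$ is noetherian. Let $\Sigma$ be a finite set of places containing those above $p\infty$ and those ramified in $\cG$ or $T$.

By \cite[Proposition 1.6.5]{FK}, the cohomology of $G_{F,\Sigma}$ with coefficients in $T\otimes R$ is computed by a bounded complex of finitely generated projective right $R$-modules, compatibly with change of coefficients. The same holds for each $G_{F_v}$. For a left $R$-module $M$, let $h(M)$ and $h_v(M)$ be $H^1$ of these complexes tensored with $M$. They are \emph{definable} functors in the sense of the appendix. For a continuous representation $M$ of $\cG$ over $\F_p$, $\Z_p$ or $\Q_p$ they equal $H^1(G_{F,\Sigma},T\otimes M)$ and $H^1(F_v,T\otimes M)$.

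Now fix $i$ and $n_1,\dots,n_{i-1}$, and write $\fp=\fp_i$. For numbers $a_n\ge0$ put
\[
[a_n]_i=\limsup_{n_i\to\infty}\cdots\limsup_{n_k\to\infty}\frac{a_n}{\dim M_n}.
\]
A family of numbers, or of vector spaces, is \emph{negligible} if this vanishes for the absolute values, or for the dimensions. Let
\[
\Lambda=\Z_p[[\cK_i\times\dots\times\cK_k]],\qquad P_n=\Z_p\Bigl[\prod_{j\ge i}Z_{j,n_j}\Bigr],\qquad \M=\Ind_L^F(W'\otimes\Lambda),
\]
where $W'$ is a stable $\Z_p$-lattice in $W\otimes\Q_p[\prod_{j<i}Z_{j,n_j}]$. Then $\M$ is an $(R,\Lambda)$-bimodule, free of finite rank over $\Lambda$. The module $M_n^\circ=\M\otimes_\Lambda P_n$ is a lattice in $M_n\otimes\Q_p$.

\begin{proposition}\label{P:local}
Let $\cY\subset h_\fp(\M)$ be a $\Lambda$-submodule, and let $Y_n$ be the image of $\cY\otimes_\Lambda P_n[1/p]$ in $H^1(F_\fp,V\otimes M_n)$. Then, up to a negligible error,
\[
\dim(Y_n\cap H^1_f)\le(1-p^{-3})\dim Y_n .
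\]
\end{proposition}

\begin{proof}
Let $n^-$ be $n$ with $n_i$ lowered by $3$. The surjection $P_n\to P_{n^-}$ induces
\[
\theta\colon h_\fp(M_n^\circ)\to h_\fp(M_{n^-}^\circ/p).
\]
We first claim that the crystalline classes have negligible image under $\theta$.

Choose a finite Galois extension $\kappa/F_\fp$ that contains all completions of $L$ above $\fp$, trivializes the conjugates of $W'$, and makes the conjugates of $\rho_j$ unramified for $j>i$. Over $\kappa$, the lattice $M_n^\circ$ is a sum of a fixed number of permutation modules on $\prod_{j\ge i}Z_{j,n_j}$. By Shapiro's lemma, the crystalline classes over $\kappa$ come from points of $E$ over the fields of the orbits, and $\theta$ becomes the norm modulo $p$.

Apply lemma \ref{L:steep} to almost every $z\in\PP^1(\Q_p)$. All but a proportion $o(1)$ of the points at level $n^-$ lie below a tower of three steep extensions, as $n_i\to\infty$, uniformly in the later indices. Their orbits contribute nothing, by lemma \ref{L:norm}. Each remaining orbit contributes at most a constant times its size. Finally, the kernel of restriction to $\kappa$ on $h_\fp(M_{n^-}^\circ/p)$ has dimension at most a constant times the number of orbits. This number is negligible, again by lemma \ref{L:steep}. The claim follows.

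We may enlarge $\cY$ so that $h_\fp(\M)/\cY$ has no $p$-torsion, since this does not change $Y_n$. Then $\cY/p$ injects into $h_\fp(\M)/p$, hence into $h_\fp(\M/p)$. Let $\varrho$ be the normalized rank of $\cY/p$ over $\Lambda/p$, and let $Y_n^\circ$ be the image of $\cY\otimes P_n$ in $h_\fp(M_n^\circ)$. Now $\theta(Y_n^\circ)$ is the image of $\cY\otimes P_{n^-}/p$. By lemma \ref{L:exact}, up to negligible errors,
\[
\dim\theta(Y_n^\circ)=\varrho\rank P_{n^-}=p^{-3}\varrho\rank P_n\ge p^{-3}\dim Y_n .
\]
The quotient of $Y_n^\circ$ by its crystalline classes is a free $\Z_p$-module of rank $\dim Y_n-\dim(Y_n\cap H^1_f)$. By the claim it surjects onto $\theta(Y_n^\circ)$ modulo a negligible subspace.
\end{proof}

\section{Elliptic Chabauty}\label{S:rank}

We turn to the rank bound. For an Artin representation $\Theta$ of $G_F$ over $\Q$, put
$\rk_F\Theta=\dim_\Q(E(\Qbar)\otimes\Theta)^{G_F}$.
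This is the rank over $F$ of the twisted power $E\otimes\Theta$, an abelian variety of dimension $\dim\Theta$ defined up to isogeny. It is additive in $\Theta$ and invariant under induction.

\begin{proposition}\label{P:rank}
For every $\beta>0$ there are $k$ and $C$, depending only on $p$ and $\beta$, with the following property. For any data as in section \ref{S:modular} with $N>k$, there are $n_1,\dots,n_{k-1}$ such that, for all large $n_k$, the irreducible constituents $\Theta$ of $M_n$ with $\rk_F\Theta>C\dim\Theta$ have total dimension at most $\beta\dim M_n$.
\end{proposition}

The point is that $C$ does not depend on $N$. One prime $\fp_i$ will control only a small proportion of the constituents, which is why we use $k$ of them.

Let $\Theta$ be an Artin representation of $\cG$ over $\Q_p$. Consider the classes in $H^1(G_{F,\Sigma},V\otimes\Theta)$ that vanish at $\fp_j$ for all $j\ne i$ and lie in $H^1_f$ at the primes above $p$ other than $\fp_1,\dots,\fp_k$. Let $\cL_i(\Theta)$ be their image in $H^1(F_{\fp_i},V\otimes\Theta)$. The latter space has dimension $2\dim\Theta$, and $H^1_f$ has dimension $\dim\Theta$. Put
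\[
u_i(\Theta)=\dim(\cL_i(\Theta)\cap H^1_f)/\dim\Theta\in[0,1].
\]
The local cohomology of $V\otimes\Theta$ vanishes away from $p$. So if $\Theta$ is self-dual, global reciprocity makes $\cL_i(\Theta)$ isotropic for the local Tate pairing, and
\begin{equation}\label{E:iso}
\dim\cL_i(\Theta)\le\dim\Theta .
\end{equation}

\begin{lemma}\label{L:definable}
Let $v\mid p$, and let $\cG'$ be a quotient of $\cG$ in which inertia at $v$ is finite. On Artin representations of $\cG'$, the subspace $H^1_f\subset h_v$ is given by a functor definable over $R'=\Z_p[[\cG']]$. In particular $\cL_i$ is given by a functor definable over $R$.
\end{lemma}

\begin{proof}
Let $\mathcal N\subset h_v(R')$ be the inverse limit, over the finite layers $F'$, of the $p$-adic completions of $E(F'\otimes F_v)$. It is finitely generated. Beyond some layer the extensions are unramified above $v$, so the norm maps are surjective, $E$ having good reduction. Hence the image of $\mathcal N\otimes_{R'}\Theta\to h_v(\Theta)$ is $H^1_f$ when $\Theta=\Q_p[\Gal(F'/F)]$, and so also for its summands. This image is a definable functor.
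\end{proof}

For a constructible set $\cU$ of irreducible $\Q_p$-representations of $\cG$ (see the appendix), let $M_n^\cU$ be the sum of the constituents of $M_n\otimes\Q_p$ lying in $\cU$.

\begin{lemma}\label{L:average}
Fix $n_1,\dots,n_{i-1}$. If $\cU$ is constructible and stable under duality, then
\[
[\dim(\cL_i(M_n^\cU)\cap H^1_f)]_i\le(1-p^{-3})\,[\dim M_n^\cU]_i .
\]
\end{lemma}

\begin{proof}
Write $\cU=\bigcup_l\{\Theta:\fb_l\Theta=0,\ \fa_l\Theta\ne0\}$. For any $R$-module $M$ put $M^\cU=\sum_l\{x\in\fa_lM:\fb_lx=0\}$. This agrees with the previous notation on the semisimple modules $M_n\otimes\Q_p$. The functor
\[
\cY(M)=\cL_i(M)\cap\mathrm{im}\bigl(h_{\fp_i}(M^\cU)\to h_{\fp_i}(M)\bigr)
\]
is definable, and $\cY(M_n\otimes\Q_p)=\cL_i(M_n^\cU)$. By lemma \ref{L:exact}, the image of $\cY(\M)\otimes P_n[1/p]$ has negligible codimension in this space. Apply proposition \ref{P:local} and \eqref{E:iso}.
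\end{proof}

\begin{lemma}\label{L:sieve}
Put $c=p^{-3}$. There are $n_1,\dots,n_{k-1}$ such that, for all large $n_k$, the following holds. Outside a proportion $(1-c/4)^k$ of the dimension of $M_n\otimes\Q_p$, each constituent $\Theta$ satisfies $\min(u_i(\Theta),u_i(\Theta^*))\le1-c/4$ for some $i$.
\end{lemma}

\begin{proof}
We choose in turn $n_i$ and a self-dual constructible set $\cU_i$ with $[\dim M_n^{\cU_i}]_{i+1}\le(1-c/4)^i$, such that the constituents outside $\cU_i$ satisfy the stated inequality. Here $[\,\cdot\,]_{k+1}$ involves no limit. Let $\cU_0$ be everything.

Suppose that stage $i-1$ is complete. By lemma \ref{L:average}, every large $n_i$ satisfies
\[
[\dim(\cL_i(M_n^{\cU_{i-1}})\cap H^1_f)]_{i+1}\le(1-3c/4)(1-c/4)^{i-1}.
\]
Fix such an $n_i$. The remaining $M_n$ factor through a quotient $\cG'$ of $\cG$ with finite inertia at $\fp_i$. By lemmas \ref{L:definable} and \ref{L:constructible}, there is a constructible set $\cU$ of representations of $\cG'$ such that, on Artin representations of $\cG'$, we have $u_i\ge1-c/2$ inside $\cU$ and $u_i\le1-c/4$ outside it. Put $\cU_i=\cU_{i-1}\cap\cU\cap\cU^*$. Then
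\[
[\dim M_n^{\cU_i}]_{i+1}\le\frac{1-3c/4}{1-c/2}(1-c/4)^{i-1}\le(1-c/4)^i.\qedhere
\]
\end{proof}

In the other direction, large rank forces every $u_i$ to be close to $1$. We use the $p$-adic form of Waldschmidt's algebraic subgroup theorem \cite{Wa1,Wa2}; see \cite{Wa3} for its use on Mordell--Weil groups. In the case we need, it reads as follows.

\begin{quote}
Let $\mathbf A$ be an abelian variety of dimension $d$ over $\Qbar\subset\C_p$. Let $\Gamma\subset\mathbf A(\Qbar)$ be finitely generated, and suppose that its $p$-adic logarithms lie in a subspace of codimension $\nu>0$. Then some proper abelian subvariety $H$ satisfies
$\rank(\Gamma/\Gamma\cap H)\le2\dim(\mathbf A/H)\,(d-\nu)/\nu$.
\end{quote}

\begin{lemma}\label{L:trans}
Let $\Theta$ be an irreducible Artin representation of $\cG$ over $\Q$ whose conjugates under $\Gal(F/\Q)$ are pairwise non-isomorphic. If $\rk_F\Theta>C\dim\Theta$ with $C>0$, then $u_i(\Theta\otimes\Q_p)\ge1-2k^2/C$ for every $i$.
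\end{lemma}

\begin{proof}
Put $A=E\otimes\Theta$ and $m=\dim\Theta$. Choose $\tau_j\in\Gal(F/\Q)$ carrying $\fp_j$ to $\fp_1$, and put $\mathbf A=\prod_jA^{\tau_j}$. Then $\mathbf A(F_{\fp_1})=\prod_jA(F_{\fp_j})$, and $\Gamma=A(F)$ embeds diagonally in $\mathbf A(F)$.

As $E$ has no complex multiplication, the factors $A^{\tau_j}$ are simple and pairwise non-isogenous over $F$. Let $H\subset\mathbf A_\Qbar$ be a proper abelian subvariety. The group $\Gamma\cap H$ lies in the intersection of the $G_F$-conjugates of $H$. The identity component of that intersection is the product of a proper subset of the factors. Since $\Gamma$ injects into each factor, $\Gamma\cap H$ is finite.

By Waldschmidt's theorem, the span of $\log\Gamma$ therefore has codimension $\nu\le2(km)^2/\rk_F\Theta\le2k^2m/C$. Its intersection with the Lie algebra of the $i$th factor has dimension at least $m-\nu$. The Kummer map embeds this intersection in $\cL_i(\Theta\otimes\Q_p)\cap H^1_f$.
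\end{proof}

\begin{proof}[Proof of proposition \ref{P:rank}]
Choose $k$ with $(1-c/4)^k\le\beta/4$, put $C=32k^3/c$, and take $n$ as in lemma \ref{L:sieve}.

Let $e$ bound the orders of the inertia groups in $\cG$ at the primes above $p$ other than the $\fp_i$. The constituents on which inertia at $\fp_k$ has order at most $e$ are all fixed by one open subgroup of that inertia group. By lemma \ref{L:steep} they form a proportion at most $\beta/2$ of $M_n$ for large $n_k$. For any other constituent, consider the set of primes above $p$ where inertia has order greater than $e$. It is nonempty and has at most $k<N$ elements. Since $N$ is prime, the conjugates of such a constituent are distinct.

Let $\Theta$ be such a constituent, with $\rk_F\Theta>C\dim\Theta$. By lemma \ref{L:trans}, the mean of $1-u_i$ over the constituents of $\Theta\otimes\Q_p$, weighted by dimension, is at most $c/16k$. So those with $u_i\le1-c/4$ form a proportion at most $1/4k$. The same holds for their duals, because $\Theta$ is self-dual. Summing over $i$, at least half of $\Theta\otimes\Q_p$ lies in the exceptional part of lemma \ref{L:sieve}. These $\Theta$ thus form a proportion at most $2(1-c/4)^k\le\beta/2$ of $M_n$.
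\end{proof}

\begin{proof}[Proof of theorem \ref{T:main}]
Let $H_1\supset H_2\supset\cdots$ be characteristic open subgroups of $\Pi^g$ with trivial intersection. The twists of $\widetilde X/H_j$ correspond to conjugacy classes of sections of $\Pi/H_j\to G_K$. Suppose that for each $j$ some everywhere locally soluble twist has no quotient $A$ as required. Both properties pass from a cover to the curves below it. So the corresponding sections form an inverse system of nonempty finite sets, and we may choose a section $s$ in the limit. By compactness, $\widetilde X/s(G_K)$ has points everywhere locally. We derive a contradiction by producing $A$.

Put $d=[K:\Q]$, and take $k$ and $C$ from proposition \ref{P:rank} with $\beta=1/2d$. Choose a prime $N>\max(2,k,d,2Cd/\varepsilon)$, and carry out the construction of section \ref{S:modular}. The field $K'=KF\subset L$ satisfies $[K':K]=N$ and $[K':F]=d$. Take $n$ as in the proposition, with $n_k$ large.

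Decompose $\Ind_L^{K'}W_n$ into irreducible representations $\Xi$ over $\Q$. Each constituent of $\Ind_{K'}^F\Xi$ has dimension at least $\dim\Xi$, by Frobenius reciprocity. Discard those $\Xi$ for which some such constituent $\Theta$ has $\rk_F\Theta>C\dim\Theta$. This removes dimension at most $\beta\dim M_n$, which is half of the total. The sum $\Xi_0$ of the others satisfies
\[
\rk_K\Ind_{K'}^K\Xi_0=\rk_F\Ind_{K'}^F\Xi_0\le Cd\dim\Xi_0=\frac{Cd}N\dim\Ind_{K'}^K\Xi_0 .
\]
By lemma \ref{L:realize}, for large $n_k$ the image $\Xi_1$ of $\Ind_{K'}^K\Xi_0$ in $\cV$ has at least half of its dimension. Hence $\Xi_1\ne0$ and $\rk_K\Xi_1\le\varepsilon\dim\Xi_1$.

Choose $j$ such that $H_j$ fixes $\Xi_1$, and let $Y=\widetilde X/H_js(G_K)$. Then $\Xi_1$ is a Galois-stable subspace of $\Hom_\Qbar(\Jac Y,E)\otimes\Q$. Let $\Xi_\Z$ be its lattice of homomorphisms. Since $\mathrm{End}(E_\Qbar)=\Z$, evaluation is a surjection $\Jac Y\to A=\Hom(\Xi_\Z,E)$ over $K$. Rational Artin representations are self-dual, so $\rank A(K)=\rk_K\Xi_1\le\varepsilon\dim A$. This contradicts the choice of $s$.
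\end{proof}

\begin{remark}
The finiteness of $X(K)$ was not assumed. The isogeny theorem enters only in (S2), and for $E=X_0(11)$ the earlier theorem of Serre \cite[IV.2.3]{Ser} suffices there. Taking $\varepsilon<1$, we deduce from Chabauty's theorem of 1941 both Mordell's conjecture for these curves and the theorem of Darmon and Granville, over every number field.
\end{remark}

\appendix
\section{Dimensions of specializations}

We collect the algebra used above. All rings are noetherian on both sides, and right modules are finitely generated. If $R$ is prime, with simple artinian ring of fractions $Q$, the \emph{normalized rank} of a right module $M$ is $\varrho(M)=\mathrm{length}(M\otimes Q)/\mathrm{length}(Q)$. It is additive in exact sequences and vanishes exactly on torsion modules.

The first lemma rests on Stafford's method of generating modules \cite{Sta}; compare \cite{JL}.

\begin{lemma}\label{L:stafford}
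Let $R$ be prime. Let $\delta\ge0$ be a function on right modules, additive on direct sums, with $\delta(R)=1$. Suppose that $\delta(M'')\le\delta(M)\le\delta(M')+\delta(M'')$ whenever $M'\to M\to M''\to0$ is exact, and that $\delta(R/\fa)=0$ for every nonzero two-sided ideal $\fa$. Then $\delta=\varrho$.
\end{lemma}

\begin{proof}
Suppose that $\delta(M)>0$ for a torsion module $M$. We may assume that $\delta$ vanishes on its proper quotients. The last hypothesis shows that $M$ is faithful.

We construct $x\in M^j$ with $\delta(M^j/xR)=0$, by induction on $j\ge0$. Given $x$, its annihilator $I$ is nonzero, so $yI\ne0$ for some $y\in M$. Then $M^{j+1}/(x,y)R$ is an extension of $M^j/xR$ by $M/yI$, which completes the induction. Now $j\delta(M)\le\delta(xR)\le1$ for all $j$, a contradiction. So $\delta$ vanishes on torsion modules.

For any $M$, some power $M^l$ has a free submodule with torsion quotient. Hence $\delta(M)\le\varrho(M)$. Applying this to the kernel of a surjection $R^a\to M$ gives the opposite inequality.
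\end{proof}

Consider the subfunctors of $M\mapsto M^a$, on left $R$-modules, obtained by projecting the solution set in $M^{a+b}$ of finitely many homogeneous $R$-linear equations. They are closed under sums, intersections, and images and preimages under matrices over $R$. They include $\fa M$ and $\{x:\fb x=0\}$ for two-sided ideals $\fa,\fb$. A quotient of one such subfunctor by another is called \emph{definable}. Its dimension at a finite-dimensional module $\Theta$ is an integer combination of numbers $\dim(M\otimes_R\Theta)$, for fixed right modules $M$.

Let $R=\Z_p[[\cG]]$. A set of irreducible finite-dimensional $\Q_p$-representations is \emph{constructible} if it is a finite union of sets $\{\Theta:\fb\Theta=0,\ \fa\Theta\ne0\}$, with $\fa,\fb$ two-sided ideals. Such sets are closed under finite intersections and duality.

\begin{lemma}\label{L:constructible}
Let $\mathsf F$ be definable and $\eta>0$. The irreducible representations are covered by finitely many constructible sets, on each of which $\dim\mathsf F(\Theta)/\dim\Theta$ varies by at most $\eta$.
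\end{lemma}

\begin{proof}
We may take $\mathsf F=M\otimes_R-$. We use noetherian induction on the quotients $R'$ of $R[1/p]$. Every simple module is killed by a minimal prime, so we may assume that $R'$ is prime. It suffices to find $\fa\ne0$ such that the ratio is within $\eta/2$ of $\varrho(M\otimes R')$ whenever $\fa\Theta\ne0$.

If no such $\fa$ exists, the sets of counterexamples for the various $\fa$ form a filter base, since $R'$ is prime. Take the limit of $\dim(-\otimes\Theta)/\dim\Theta$ along an ultrafilter containing them. It satisfies the hypotheses of lemma \ref{L:stafford}, because $\fa\Theta\ne0$ implies $\fa\Theta=\Theta$. But it differs from $\varrho$ at $M\otimes R'$.
\end{proof}

The last lemma is an analogue, for the modules $P_n$ of section \ref{S:local}, of Harris's estimate for regular representations \cite{Har}. The group $\cK_i\times\dots\times\cK_k$ has no nontrivial finite normal subgroup. Hence $\Lambda/p$ is prime \cite[Theorem A]{AB}, and so is $\Lambda[1/p]$.

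\begin{lemma}\label{L:exact}
Let $(\Lambda',P_n')$ be $(\Lambda/p,P_n/p)$ or $(\Lambda[1/p],P_n[1/p])$. For every right $\Lambda'$-module $M$, the families
\[
\dim(M\otimes P_n')-\varrho(M)\dim P_n'\qquad\text{and}\qquad\mathrm{Tor}_1^{\Lambda'}(M,P_n')
\]
are negligible. If $M$ is an $(R,\Lambda')$-bimodule and $\mathsf F$ is definable over $R$, then $\mathsf F(M)\otimes P_n'\to\mathsf F(M\otimes P_n')$ has negligible kernel and cokernel.
\end{lemma}

\begin{proof}
It suffices to prove that $M\otimes P_n'$ is negligible for torsion $M$. The last paragraph of the proof of lemma \ref{L:stafford} then gives the first assertion, and the additivity of $\varrho$ gives the second. So $-\otimes P_n'$ is exact modulo negligible families, which gives the third.

Let $G$ be the kernel of $\PGL_2(\Z_p)\to\PGL_2(\F_p)$. Each $\cK_j$ contains a conjugate of $G$ with finite index, and a torsion module remains torsion over the Iwasawa algebra of $G^t$, where $t=k-i+1$. That algebra is a domain. So we must show that $P_n'/fP_n'$ is negligible for each nonzero $f$ in it. Dividing $f$ by a power of $p$ and reducing, we need only treat $f\in\F_p[[G^t]]$. We induct on $t$.

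For $t=1$, every nonzero prime ideal of $\F_p[[G]]$ is the maximal ideal \cite[Theorem C]{AWZ}. So every nonzero two-sided ideal has finite index. The modules $P_n/p$ have boundedly many generators, and their dimensions tend to infinity. Lemma \ref{L:stafford} therefore applies to the limit of $\dim(-\otimes P_n/p)/\rank P_n$ along any nonprincipal ultrafilter. This proves the case $t=1$.

For $t>1$, put $\Omega=\F_p[[G^{t-1}]]$ and $P=\F_p[Z_{i,n_i}]$. By induction, the inner limits of $\dim P_n/(p,f)P_n$, divided by $\rank P_n$, equal
\[
\rank_\Omega\bigl((P\otimes\Omega)/f(P\otimes\Omega)\bigr)/\dim P .
\]
Expand $f$ in the standard ordered monomials of $\Omega$, with coefficients in $\F_p[[G]]$. Let $f_0$ be the first nonzero coefficient in the graded lexicographic order. The graded ring of $\Omega$ is a polynomial ring, so leading monomials multiply. Hence, if $f_0$ is injective on a subspace $P_0\subset P$, then $f$ is injective on $P_0\otimes\Omega$. The displayed ratio is thus at most $\dim(P/f_0P)/\dim P$, which tends to $0$ by the case $t=1$.
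\end{proof}

\end{document}
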